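\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmp}{Example}[section]
\newtheorem{asmpt}{Assumption}[section]

\title{Effective bounds for equivariant Szeg\H{o} kernels,\\ and saturation of Kronecker coefficients\\ up to polynomially many boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a compact connected Lie group $G$ act on a polarized projective manifold. The asymptotics of equivariant Szeg\H{o} kernels relate isotypical components to the moment map, but only beyond a level that depends on the manifold and on the point. We prove a lower bound of optimal order that holds at every point and every level $k\ge1$. It concerns the sum of the kernels over a window of weights, whose radius is independent of $k$ and polynomial in $\dim G$ and in the size of the moment map. Hence moment polytopes are approximated in degree $k$ at the optimal rate $1/k$, uniformly in the variety. For linear actions we also compare single multiplicities with symplectic volumes, uniformly across walls. In particular, Kronecker coefficients with $n$ rows are saturated after adding $O(n^4)$ boxes, and they are asymptotic to volumes at distance $\gg n^7$ from the boundary of the moment cone.
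\end{abstract}

\section{Introduction}

Let $A$ be a very ample line bundle, of degree $\deg A$, on a connected projective manifold $M$ of complex dimension $d$. Let $G$ be a compact connected Lie group, of dimension $d_G\ge 1$ and rank $r_G$, that acts holomorphically on $M$ and linearly on $A$. We fix an invariant Hermitian product on $W:=H^0(M,A)$ and give $A$ the induced Fubini--Study metric.

Our normalizations are those of Paoletti \cite{pao}. The curvature of $A$ is $-2i\omega$, and $\Phi:M\to\mathfrak g^\vee$ is the moment map for $2\omega$ given by the linearization. The unit circle bundle $X\subset A^\vee$ has volume $\pi^d\deg A/d!$. Choose a maximal torus, with Lie algebra $\mathfrak t$, and a set $R^+$ of positive roots, with half sum $\delta$. We write $V_\lambda$ for the irreducible representation of highest weight $\lambda$, and $d_\lambda$ for its dimension. The Hardy space of $X$ splits as
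$$
H(X)=\bigoplus_{k,\lambda}H(X)_{k,\lambda},
$$
where $H(X)_{k,\lambda}$ is the $V_\lambda$-isotypical part of $H^0(M,A^{k})$. Let $\Pi_{k,\lambda}$ be the kernel of the orthogonal projector onto $H(X)_{k,\lambda}$. For $x\in X$ lying over $m\in M$, let $\Phi_+(x)=\Phi_+(m)$ be the dominant element in the coadjoint orbit of $\Phi(m)$.

The principle of Heckman and Guillemin--Sternberg \cite{he,gs} is that the weights $\lambda$ seen at $x$ are those near $k\,\Phi_+(x)$, and that multiplicities are volumes of reduced spaces. Its local form was established by Ma and Zhang \cite{mz} at a regular zero level, and in \cite{pao} along regular rays of weights, under transversality and freeness hypotheses. Galasso \cite{ga} has studied scaling limits at singular points. These are all statements about a fixed action as $k\to+\infty$. They do not say how large $k$ must be, and this matters in the basic examples, such as spaces of tensors, where the dimension is itself a parameter. There, even the first degree in which an invariant is nonzero at a given point can be exponentially large \cite{dem}.

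To our knowledge, the estimates that are uniform in the variety come from concentration of measure, and they locate weights only within a distance of order $\sqrt k$ from $k\,\Phi_+(x)$; see \cite{cm,bci,bcv,fw}. Finite generation gives a bounded distance, but with a constant that depends on the variety. We shall obtain a bounded distance with an explicit polynomial constant, and with no transversality, freeness or regularity hypothesis.

\begin{defn}\label{defn:main}
Fix an invariant Euclidean product on $\mathfrak g\cong\mathfrak g^\vee$. Let $\varpi_i$ be the fundamental weights of $[\mathfrak g,\mathfrak g]$, extended by zero on the center.
\begin{enumerate}
\item A number $N>0$ is a \emph{bound} for a representation if its weights, and the $\varpi_i$, have length at most $N$. Given $N$, we set
$$R:=52\,N\,d_G^2 .$$
\item $b:=\sum d_\tau^2$, summed over the dominant weights $\tau$ of $[\mathfrak g,\mathfrak g]$ with $|\tau|\le R$.
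\item If $p=z+\sum_i t_i\varpi_i$, with $z$ central and $t_i\ge0$, then $\lfloor p\rfloor:=z+\sum_i\lfloor t_i\rfloor\varpi_i$. This is a dominant weight of the universal cover of $G$.
\end{enumerate}
\end{defn}

The larger of $\max|\Phi|$ and $\max_i|\varpi_i|$ is a bound for $W$, if it is nonzero. So $R$ and $b$ do not involve the dimension, the degree or the curvature of $M$.

\begin{thm}\label{thm:szego}
Let $N$ be a bound for $W$. For every $x\in X$ and every $k\ge1$, setting $p:=k\,\Phi_+(x)$, we have
$$
\sum_{|\lambda-p|\le R}\Pi_{k,\lambda}(x,x)\ \ge\
\frac{\max\{1,\,d_{\lfloor p\rfloor}/b\}}{5\,\deg A}\,
\left(\frac{k}{2\pi}\right)^{d}k^{-d_G/2}.
$$
\end{thm}

If $\Phi_+(x)=0$, the right hand side has the order $k^{d-d_G/2}$ found in \cite{mz}. If $\Phi_+(x)$ is regular, it has the order $k^{d-r_G/2}$, which is the one found in \cite{pao} for the group $G\times S^1$. The window cannot be replaced by a single weight (Example \ref{exmp:window}).

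\begin{cor}\label{cor:polytope}
Let $Y\subseteq M$ be an irreducible closed invariant subvariety, possibly singular. Let $\Gamma_k(Y)$ be the set of highest weights in the degree $k$ part of its homogeneous coordinate ring. For every $k\ge1$, the Hausdorff distance between $\frac1k\Gamma_k(Y)$ and the moment polytope $\Phi_+(Y)$ is at most $R/k$.
\end{cor}

Both statements come from a result on product states. If $u$ is a unit vector in a finite dimensional unitary representation, define $\Phi(u)\in\mathfrak g^\vee$ by $\langle\Phi(u),\xi\rangle=-i\langle\xi u,u\rangle$. Let $P_\lambda$ denote the isotypical projectors.

\begin{thm}\label{thm:product}
Let $u_1,\dots,u_k$ be unit vectors in representations of $G$ that have a common bound $N$. Let $p$ be the dominant conjugate of $\sum_j\Phi(u_j)$. Then
$$
\sum_{|\lambda-p|\le R}\big\|P_\lambda(u_1\otimes\cdots\otimes u_k)\big\|^2\ \ge\
\frac15\,\max\{1,\,d_{\lfloor p\rfloor}/b\}\,k^{-d_G/2}.
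$$
\end{thm}

For a torus, the left hand side is the probability that a sum of independent lattice vectors falls near its mean. Its positivity is then the Shapley--Folkman theorem \cite{st}, and lower bounds of this order for random signed sums are due to Beck \cite{be}. In general the $\xi\in\mathfrak g$ are non-commuting observables, and there is no such sum to round. Our proof combines the Kirillov character formula, which is also the main tool of \cite{pao}, with the shifting trick of \cite{gs} and with a test function from the theory of sphere packings \cite{yu,ce}.

For linear actions we can estimate single multiplicities. Let $M=\mathbb P(W^\vee)$, so that $H(X)$ is the completion of $\mathrm{Sym}(W)$. Let $m(\lambda)$ be the multiplicity of $V_\lambda$ in $\mathrm{Sym}(W)$, and let $\Lambda$ be the weight lattice of $G$. The set $\Gamma:=\{\lambda:m(\lambda)>0\}$ is a semigroup. It spans the \emph{moment cone} $\mathcal C=\mathbb R_{\ge0}\cdot\Phi_+(M)$ \cite{ne,br}.

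\begin{asmpt}\label{asmpt:linear}
$G\leqslant U(W)$ contains the scalars, and $\Gamma$ generates the group $\Lambda$.
\end{asmpt}

\begin{defn}\label{defn:admissible}
Let $w_0,\dots,w_d$ be the weights of $W$. Let $Z$ be the set of all vectors of one of the forms $\sum_i s_iw_i$ or $\sum_{\alpha\in R^+}s_\alpha\alpha$, with coefficients in $[-1,1]$. An element $\tau\in\Lambda$ is \emph{admissible} if $\tau+Z\subset\mathcal C$ and $(\tau+Z)\cap\Lambda\subset\Gamma$.
\end{defn}

Admissible elements exist under Assumption \ref{asmpt:linear}, because each of the finitely many points of $Z\cap\Lambda$ is a difference of two elements of $\Gamma$. Put $c:=d+1-(d_G+r_G)/2$.

\begin{thm}\label{thm:mult}
Under Assumption \ref{asmpt:linear}, there is a positive continuous function $v$ on the interior of $\mathcal C$, homogeneous of degree $c$, with the following property. If $\tau$ is admissible, $t>2$, and $\lambda\in\Lambda\cap(t\tau+\mathcal C)$, then
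$$
\left(1-\frac2t\right)^{c}\ \le\ \frac{m(\lambda)}{v(\lambda)}\ \le\ \left(1+\frac2t\right)^{c}.
$$
\end{thm}

In particular $v(\lambda)=\lim_k k^{-c}m(k\lambda)$. So $v$ is the Duistermaat--Heckman function, that is, the normalized volume of the reduced space \cite{he,gs,cdkw}. Since $\dim H(X)_{k,\lambda}=d_\lambda m(\lambda)$ in the appropriate degree $k$, this is an effective form, for linear actions, of the dimension formula of \cite{pao}. The relative error depends only on the distance from the boundary of $\mathcal C$, and not on the distance from the critical values of $\Phi$. The proof starts from a box spline identity of the kind used in \cite{dm,dv,mcs}, which compares averages of $m$ and $v$. We turn it into a pointwise estimate by monotonicity.

Our main application is to $W=(\mathbb C^n)^{\otimes\ell}$, with $n\ge2$, $\ell\ge3$ and the action of $U(n)^\ell$. Here $\Lambda$ consists of the $\ell$-tuples of vectors in $\mathbb Z^n$ with a common sum, called the \emph{size}. The multiplicity $m(\gamma)$ is the Kronecker coefficient $g(\gamma)$ of the tuple of partitions $\gamma$, and $\mathcal C$ is the cone of marginal spectra of tensors. In contrast with Littlewood--Richardson coefficients \cite{kt}, saturation fails: there are many $\gamma\in\mathcal C\cap\Lambda$ with $g(\gamma)=0$ \cite{bor,imw}. Indeed, deciding whether $g(\gamma)>0$ is NP-hard \cite{imw}, whereas membership in $\mathcal C$ is in NP and in coNP \cite{bcmw}. The next result confines the failure to a boundary layer of polynomial width.

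\begin{thm}\label{thm:kron}
\begin{enumerate}
\item There is an explicit $\tau\in\Gamma$, of size at most $210\,\ell^3n^6\sqrt{\ell+n}$, such that $g(\gamma+\tau)>0$ for every $\gamma\in\mathcal C\cap\Lambda$.
\item Let $\ell=3$. There is an explicit admissible $\tau$ of size at most $12\,n^4$, and $g(\gamma+3\tau)>0$ for every $\gamma\in\mathcal C\cap\Lambda$.
\item Let $\ell=3$ and $\gamma\in\mathcal C\cap\Lambda$. If the $\ell^1$-distance $\rho$ from $\gamma$ to the boundary of $\mathcal C$ in $\Lambda\otimes\mathbb R$ is at least $144\,n^7$, then
$$
\left|\frac{g(\gamma)}{v(\gamma)}-1\right|\le\frac{144\,n^7}{\rho}.
$$
\end{enumerate}
\end{thm}

Estimates of the last kind were obtained for Littlewood--Richardson coefficients by Narayanan \cite{na}, using hive polytopes. Our argument needs no polytopal model. Since $v$ is log-concave \cite{ok}, it also follows that Kronecker coefficients are log-concave up to a factor $1+O(n^7/\rho)$ in this range. Exact log-concavity of multiplicities is false in general \cite{cdw}.

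We do not claim that the exponents of $d_G$, $\ell$ and $n$ are optimal. Theorem \ref{thm:mult} is proved only for linear actions.

\section{Examples}

We test the statements in some simple cases.

\begin{exmp}\label{exmp:window}
Let an $r$-dimensional torus act on $W=\mathbb C^{r+1}$ with weights
$$-e_1,\quad e_1-2e_2,\quad\dots,\quad e_{r-1}-2e_r,\quad e_r.$$
Their linear relations are the multiples of $(1,1,2,4,\dots,2^{r-1})$. Hence $0$ lies in the moment polytope of $\mathbb P(W^\vee)$, but $\Pi_{k,0}=0$ unless $2^r$ divides $k$. Here $N=\sqrt5$. So no lower bound for a single weight can hold from a polynomial level onwards.
\end{exmp}

\begin{exmp}
Let $S^1$ act on $\mathbb C^2$ with weights $0$ and $N$. The highest weights in degree $k$ are $0,N,\dots,kN$. So the distance in Corollary \ref{cor:polytope} equals $N/2k$, and the dependence on $N$ and $k$ is optimal. If instead $S^1$ acts on $\mathbb C^{d+1}$ by scalars, then $m(\lambda)=\binom{\lambda+d}{d}$ and $v(\lambda)=\lambda^d/d!$. So the order $1/t$ of the error in Theorem \ref{thm:mult} is optimal too.
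\end{exmp}

\begin{exmp}
Let $G=U(n)$ and $W=\mathrm{Sym}^m\mathbb C^n$. The dimension of $W$ may be exponential in $m$ and $n$, but $N=m+\sqrt n$ is a bound. So Corollary \ref{cor:polytope} applies to every orbit closure of a form of degree $m$, with $R=52\,(m+\sqrt n)\,n^4$.
\end{exmp}

\section{Preliminaries}

From now on we write $D:=d_G$. Representations are finite dimensional and unitary. We allow representations of the universal cover of $G$, so a highest weight may have any real central component. We put $\hat f(y):=\int_{\mathfrak g}f(\xi)e^{i\langle y,\xi\rangle}\,d\xi$.

Let $j$ be the invariant function on $\mathfrak g$ given on $\mathfrak t$ by
$$
j(\xi)=\prod_{\alpha\in R^+}\frac{\sin(\alpha(\xi)/2)}{\alpha(\xi)/2}.
$$
With $dg$ the Haar probability measure, the Kirillov formula \cite{ki} for the character $\chi_\tau$ of $V_\tau$ reads
\begin{equation}\label{eqn:kirillov}
j(\xi)\,\chi_\tau(e^\xi)=d_\tau\int_G e^{i\langle \mathrm{Coad}_g(\tau+\delta),\xi\rangle}\,dg\qquad(\xi\in\mathfrak g).
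\end{equation}

\begin{lem}\label{lem:kirillov}
If $f\in C_c(\mathfrak g)$ is radial and $w$ is a vector in a representation, then
$$
\int_{\mathfrak g}f(\xi)\,j(\xi)\,\langle e^\xi w,w\rangle\,d\xi=\sum_\tau\hat f(\tau+\delta)\,\|P_\tau w\|^2 .
$$
\end{lem}

\begin{proof}
The operator $\int f(\xi)j(\xi)e^\xi\,d\xi$ commutes with $G$, so it is a scalar on $V_\tau$. Taking the trace and using (\ref{eqn:kirillov}), the scalar is $\hat f(\tau+\delta)$.
\end{proof}

For a unit vector $u$, let $q_u(\xi):=\|\xi u\|^2-\langle\Phi(u),\xi\rangle^2$. This is a nonnegative quadratic form. Both $\Phi(u)$ and $q_u$ are additive under tensor products.

\begin{lem}\label{lem:cumulant}
Let $u$ be a unit vector in a representation with bound $N$, and let $N|\xi|\le\epsilon\le1/8$. Then $q_u(\xi)\le\epsilon^2$ and
$$
\langle e^\xi u,u\rangle=\exp\Big(i\langle\Phi(u),\xi\rangle-\tfrac12q_u(\xi)+E\Big),
\qquad|E|\le\tfrac\epsilon2\,q_u(\xi).
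$$
\end{lem}

\begin{proof}
Since $\xi$ is conjugate into $\mathfrak t$, the Hermitian operator $-i\xi$ has norm at most $\epsilon$. Its spectral measure in the state $u$ is the law of a random variable $S\in[-\epsilon,\epsilon]$, with mean $\langle\Phi(u),\xi\rangle$ and variance $q:=q_u(\xi)\le\epsilon^2$. Put $S':=S-\mathbb ES$ and $\mathbb Ee^{iS'}=1-\zeta$. As $|S'|\le2\epsilon$, Taylor's formula gives
$$|\zeta-q/2|\le\mathbb E|S'|^3/6\le\epsilon q/3.$$
Hence $|\zeta|\le q\le1/64$, and $|\log(1-\zeta)+\zeta|\le|\zeta|^2\le\epsilon q/8$. Adding the two errors gives the claim.
\end{proof}

The functions in the next lemma are those of Yudin \cite{yu}; see also \cite{ce}. We need to compare their integrals against Gaussians of arbitrary, possibly degenerate, covariance.

\begin{lem}\label{lem:test}
For every $\varrho>0$ there are a number $0<\kappa\le10D^2/\varrho^2$ and continuous radial functions $f_0,f_1\ge0$, supported in $\{|\xi|\le\varrho\}$, such that
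$$
\hat f_0\ge0,\qquad \hat f_0(0)>0,\qquad\hat f_1(y)=(\kappa-|y|^2)\,\hat f_0(y).
$$
Moreover, let $Q$ be any nonnegative quadratic form, and $I(s):=\int f_0\,e^{-sQ}\,d\xi$ for $s>0$. Then $s^{D/2}I(s)$ is nondecreasing, and
\begin{equation}\label{eqn:test}
\int f_0\,Q\,e^{-sQ}\,d\xi\le\frac{D}{2s}\,I(s),\qquad
\int f_1\,e^{-sQ}\,d\xi\le\kappa\,I(s).
\end{equation}
\end{lem}

\begin{proof}
Let $\varphi\ge0$ be the first Dirichlet eigenfunction of the ball of radius $\varrho/2$, extended by zero, and let $\kappa$ be its eigenvalue. The Rayleigh quotient of $1-|\xi|^2$ on the unit ball is $D(D+4)/2$. Hence $\kappa\le2D(D+4)/\varrho^2\le10D^2/\varrho^2$.

As distributions, $\Delta\varphi+\kappa\varphi=\sigma$, where $\sigma$ is a positive multiple of the surface measure of the boundary sphere. Set $f_0:=\varphi*\varphi$ and $f_1:=\varphi*\sigma$. Since $\hat\varphi$ is real and $\hat\sigma=(\kappa-|y|^2)\hat\varphi$, the first assertions follow.

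The function $\varphi$ is radially nonincreasing. So is $f_0$, as one sees by writing $\varphi$ as a superposition of indicator functions of centered balls. Therefore
$$s^{D/2}I(s)=\int f_0(\xi/\sqrt s)\,e^{-Q(\xi)}\,d\xi$$
is nondecreasing in $s$. Differentiation gives the first inequality in (\ref{eqn:test}). Finally, $e^{-sQ}$ is the Fourier transform of a Gaussian probability measure $\gamma_s$, possibly degenerate. Thus
$$\int f_1e^{-sQ}\,d\xi=\int\hat f_1\,d\gamma_s\le\kappa\int\hat f_0\,d\gamma_s=\kappa I(s).\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{thm:product}}

The idea is to test the matrix coefficient of the state on a ball in $\mathfrak g$ whose radius does not shrink with $k$. On this ball the coefficient is close to a Gaussian in a relative sense, whatever its covariance may be.

\begin{proof}[Proof of Theorem \ref{thm:product}]
Set $u:=u_1\otimes\cdots\otimes u_k$ and
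$$
\epsilon:=\frac1{8D},\qquad\varrho:=\frac\epsilon N.
$$
Let $\kappa,f_0,f_1$ be given by Lemma \ref{lem:test}.

\emph{Step 1: the shift.} After acting by an element of $G$, we may assume $\Phi(u)=p$. Let $\mu:=\lfloor p\rfloor$, so that $|p-\mu|\le DN$. Let $u_\mu\in V_\mu$ be a unit highest weight vector, and put
$$
w:=u\otimes\overline{u}_\mu,\qquad F(\xi):=\langle e^\xi w,w\rangle,\qquad Q:=\tfrac12q_w,
$$
where $\overline u_\mu\in V_\mu^\vee$ is the conjugate vector.

We can realize $u_\mu$ as a tensor product of highest weight vectors of fundamental representations and of a vector in a one dimensional representation. The latter contributes a pure phase to $F$, and Lemma \ref{lem:cumulant} applies to all the other factors of $w$. So for $|\xi|\le\varrho$ we have
\begin{equation}\label{eqn:F}
F=e^{i\theta-Q+E},\qquad |E|\le\epsilon\,Q,\qquad|\theta|=|\langle p-\mu,\xi\rangle|\le\tfrac18 .
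\end{equation}

We also need a bound for $Q$. The Casimir formula shows that the trace of $q_{u_\mu}$ is $2\langle\mu,\delta\rangle$. Since $\delta=\sum_i\varpi_i$ and $|p|\le kN$, we have $\langle\mu,\delta\rangle\le\langle p,\delta\rangle\le kDN^2$. Hence
\begin{equation}\label{eqn:Qbound}
Q(\xi)\le\big(\tfrac12+D\big)\,k\,\epsilon^2\le k/32\qquad(|\xi|\le\varrho).
\end{equation}

\emph{Step 2: comparison with the Gaussian.} A simple root is the difference of a fundamental weight and its reflection, so all roots have length at most $2N$. For $|\xi|\le\varrho$, each of the at most $D/2$ factors of $j$ thus lies in $[1-\epsilon^2/6,1]$. This gives $1-\frac1{64}\le j\le1$. Using (\ref{eqn:F}) and $|e^E-1|\le|E|e^{|E|}$, we obtain on this ball
$$
|jF|\le e^{-(1-\epsilon)Q},\qquad
\big|jF-e^{-Q}\big|\le\Big(\frac18+\frac1{64}\Big)e^{-Q}+\epsilon\,Q\,e^{-(1-\epsilon)Q}.
$$

Let $I(s)$ be as in Lemma \ref{lem:test}. We have $I(1-\epsilon)\le(1-\epsilon)^{-D/2}I(1)$. Since $(1-\epsilon)^D\ge7/8$, we also have $(1-\epsilon)^{-D/2}\le8/7$ and $(1-\epsilon)^{-D/2-1}\le(8/7)^{3/2}<5/4$. So (\ref{eqn:test}) yields
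\begin{align*}
\Big|\int f_0\,jF\,d\xi-I(1)\Big|&\le\Big(\frac18+\frac1{64}+\frac1{16}\cdot\frac54\Big)I(1)\le\frac14\,I(1),\\
\Big|\int f_1\,jF\,d\xi\Big|&\le\frac87\,\kappa\,I(1).
\end{align*}

\emph{Step 3: a small representation occurs.} Let $f:=3\kappa f_0+f_1$. By Lemma \ref{lem:kirillov} and Step 2,
\begin{equation}\label{eqn:positive}
\sum_\tau\hat f(\tau+\delta)\,\|P_\tau w\|^2\ge\Big(\frac94-\frac87\Big)\kappa\,I(1)\ge\kappa\,I(1).
\end{equation}
On the other hand, $\hat f(y)=(4\kappa-|y|^2)\hat f_0(y)$. This is at most $4\kappa\hat f_0(0)$ everywhere, and it is $\le0$ for $|y|\ge2\sqrt\kappa$. By the monotonicity in Lemma \ref{lem:test} and by (\ref{eqn:Qbound}),
$$
I(1)\ge k^{-D/2}I(1/k)\ge e^{-1/32}\,k^{-D/2}\hat f_0(0).
$$
Let $P$ be the sum of the projectors $P_\tau$ with $|\tau+\delta|<2\sqrt\kappa$. Then (\ref{eqn:positive}) implies
\begin{equation}\label{eqn:small}
\|Pw\|^2\ge\tfrac14e^{-1/32}\,k^{-D/2}\ge\tfrac15\,k^{-D/2}.
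\end{equation}
Note that $2\sqrt\kappa\le16\sqrt{10}\,ND^2<51\,ND^2$.

\emph{Step 4: removing the shift.} The projector $P$ commutes with every $P_\lambda\otimes1$. Hence
\begin{equation}\label{eqn:split}
\|Pw\|^2=\sum_\lambda\big\|P(P_\lambda u\otimes\overline u_\mu)\big\|^2.
\end{equation}
The multiplicity of $V_\tau$ in $V_\lambda\otimes V_\mu^\vee$ equals that of $V_\lambda$ in $V_\tau\otimes V_\mu$. It is therefore at most the multiplicity of the weight $\lambda-\mu$ in $V_\tau$. This has two consequences.

First, the weights of $V_\tau$ have length at most $|\tau|\le|\tau+\delta|$. So the term of index $\lambda$ in (\ref{eqn:split}) vanishes unless $|\lambda-\mu|<51ND^2$, and in that case $|\lambda-p|\le R$.

Second, $P$ has rank at most $b$ on $V_\lambda\otimes V_\mu^\vee$, since the central character of $\tau$ is determined by $\lambda$ and $\mu$. By Schur's lemma, the partial trace of $P$ over $V_\lambda$ is a scalar on $V_\mu^\vee$, and this scalar is at most $b/d_\mu$. Thus $\|P(a\otimes\overline u_\mu)\|^2\le(b/d_\mu)\|a\|^2$ for all $a\in V_\lambda$. The same then holds for $a$ in any multiple of $V_\lambda$.

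We conclude from (\ref{eqn:split}) that
$$
\|Pw\|^2\le\min\{1,\,b/d_\mu\}\sum_{|\lambda-p|\le R}\|P_\lambda u\|^2 .
$$
Together with (\ref{eqn:small}), this proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:szego}}

For $x\in X$, define $e_x\in W$ by $s(x)=\langle s,e_x\rangle$ for all $s\in W$, using the fixed Hermitian product of $W$. By the choice of the metric on $A$, each $e_x$ is a unit vector. Moreover $e_{gx}=g\,e_x$, and $\Phi(e_x)$ is the value of the moment map at the point below $x$. Consider the equivariant map
$$
L_k:W^{\otimes k}\to H^0(M,A^k)\subset L^2(X),\qquad(L_kT)(y):=\langle T,e_y^{\otimes k}\rangle .
$$

\begin{lem}\label{lem:restriction}
$\|L_k\|^2\le\deg A\cdot(2\pi/k)^d$.
\end{lem}

\begin{proof}
Fix $x\in X$. Let $\vartheta(s)$ be the proportion of the volume of $M$ on which $1-|\langle e_x,e_y\rangle|^2\le s$. We claim that $\vartheta(s)\le s^d$ for $0<s<1$. This is Lelong's monotonicity formula, whose proof we recall.

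In affine coordinates $z$ centered at the image of $x$, the set in question is $M\cap\{|z|^2/(1+|z|^2)\le s\}$. Along its boundary, $d^c\log(1+|z|^2)=s\,d^c\log|z|^2$. By Stokes' theorem, for almost every $s$ the ratio $\vartheta(s)/s^d$ is a constant multiple of the boundary integral of $d^c\log|z|^2\wedge(dd^c\log|z|^2)^{d-1}$. This integral is nondecreasing in $s$, because $dd^c\log|z|^2\ge0$. Letting $s\to1$ proves the claim.

It follows that
$$
\frac1{\mathrm{vol}(X)}\int_X|\langle e_x,e_y\rangle|^k\,dV_X(y)\le\int_0^1(1-s)^{k/2}\,d(s^d)
=\binom{k/2+d}{d}^{-1}\le d!\Big(\frac2k\Big)^d.
$$
The operator $L_kL_k^*$ has kernel $\langle e_{y'},e_y\rangle^k$, and $\mathrm{vol}(X)=\pi^d\deg A/d!$. The lemma now follows from the Schur test.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:szego}]
Let $T:=\sum_{|\lambda-p|\le R}P_\lambda e_x^{\otimes k}$ and $s:=L_kT$. Then $s$ belongs to the sum of the spaces $H(X)_{k,\lambda}$ with $|\lambda-p|\le R$, and $s(x)=\|T\|^2$. By Theorem \ref{thm:product}, $T\ne0$. The extremal property of reproducing kernels gives
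$$
\sum_{|\lambda-p|\le R}\Pi_{k,\lambda}(x,x)\ge\frac{|s(x)|^2}{\|s\|^2}\ge\frac{\|T\|^2}{\|L_k\|^2}.
$$
It remains to apply Theorem \ref{thm:product} and Lemma \ref{lem:restriction}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:polytope}]
The inclusion $\Gamma_k(Y)\subset k\,\Phi_+(Y)$ is classical \cite{ne,br}. Conversely, let $x$ lie over a point of $Y$. The section $s$ just constructed is a polynomial of degree $k$ in the elements of $W$, and it does not vanish at $x$. So one of its isotypical components is nonzero on $Y$. The corresponding weight belongs to $\Gamma_k(Y)$ and lies within $R$ of $k\,\Phi_+(x)$.
\end{proof}

\section{Proof of Theorem \ref{thm:mult}}

We extend $m$ by zero to all of $\Lambda$. Multiplication by a nonzero highest weight vector is injective on $\mathrm{Sym}(W)$, so
\begin{equation}\label{eqn:monotone}
m(\lambda+\gamma)\ge m(\lambda)\qquad(\lambda\in\Lambda,\ \gamma\in\Gamma).
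\end{equation}
Normalize Lebesgue measure on $\mathfrak t^\vee$ so that $\Lambda$ has covolume one. By Assumption \ref{asmpt:linear}, the weights $w_i$ span $\mathfrak t^\vee$ and lie in an affine hyperplane that misses the origin.

Let $\mathcal V$ and $B$ be the densities of the images of Lebesgue measure on $[0,\infty)^{d+1}$ and on $[0,1]^{d+1}$, respectively, under $s\mapsto\sum_is_iw_i$. Let $\mathcal P(\mu)$ be the multiplicity of the weight $\mu$ in $\mathrm{Sym}(W)$. For almost every $y$,
\begin{equation}\label{eqn:box}
\sum_{\mu\in\Lambda}\mathcal P(\mu)\,B(y-\mu)=\mathcal V(y),\qquad\sum_{\mu\in\Lambda}B(y-\mu)=1 .
\end{equation}
The first identity comes from tiling the orthant by unit cubes. The second holds because $B$ is the convolution of a probability measure with the normalized indicator function of a lattice parallelepiped.

Put $(\nabla_\alpha f)(y):=f(y)-f(y+\alpha)$, and
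$$
\tilde m:=\prod_{\alpha\in R^+}\nabla_\alpha\,\mathcal P,\qquad
\tilde v:=\prod_{\alpha\in R^+}(-\partial_\alpha)\,\mathcal V .
$$
By the Weyl character formula, $\tilde m=m$ on dominant weights. The distribution $\tilde v$ is homogeneous of degree $d+1-r_G-|R^+|=c$. We apply $\prod_\alpha\nabla_\alpha$ to the first identity in (\ref{eqn:box}), and use $\nabla_\alpha f=\int_0^1(-\partial_\alpha f)(\cdot+s\alpha)\,ds$. We obtain the following identity of distributions in $y$:
\begin{equation}\label{eqn:average}
\sum_{\mu\in\Lambda}\tilde m(\mu)\,B(y-\mu)=\int_{[0,1]^{R^+}}\tilde v\Big(y+\sum_\alpha s_\alpha\alpha\Big)\,ds .
\end{equation}

\begin{lem}\label{lem:v}
On the interior $\mathcal C^\circ$ of $\mathcal C$, the distribution $\tilde v$ is a continuous function $v\ge0$, which is either positive or identically zero. Moreover, $v(y+z)\ge v(y)$ for $y\in\mathcal C^\circ$ and $z\in\mathcal C$.
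\end{lem}

\begin{proof}
Let $h(y):=\sum_\mu m(\mu)B(y-\mu)$. The cone $\mathcal C^\circ$ lies in the open Weyl chamber. So (\ref{eqn:average}) and homogeneity show that $k^{-c}h(ky)\to\tilde v$ as distributions on $\mathcal C^\circ$, when $k\to+\infty$.

We have $h\ge0$. By (\ref{eqn:monotone}), we also have $h(ky+\lfloor ks\rfloor\gamma)\ge h(ky)$ for $\gamma\in\Gamma$ and $s>0$. In the limit, $\tilde v\ge0$ and $\partial_\gamma\tilde v\ge0$ on $\mathcal C^\circ$. By linearity, the latter holds for all $\gamma\in\mathcal C$.

Fix $y_0\in\mathcal C^\circ$ and a unit vector $e$, and choose $a>0$ with $y_0\pm ae\in\mathcal C^\circ$. Near $y_0$, each vector field $y\pm ae$ is a combination of fixed vectors of $\mathcal C$ with smooth nonnegative coefficients. Euler's relation then gives $c\,\tilde v\pm a\,\partial_e\tilde v\ge0$ near $y_0$. These inequalities pass to mollifications of $\tilde v$. Locally, the mollifications therefore either vanish or have uniformly Lipschitz logarithms. The lemma follows, since $\mathcal C^\circ$ is connected.
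\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
The set $Z$ is compact and symmetric, and it contains a neighborhood of $0$. Hence $\tau\in\mathcal C^\circ$ and $\lambda-2\tau\in\mathcal C^\circ$. We evaluate (\ref{eqn:average}) at $y=\lambda\pm\tau+\eta$, for small generic $\eta$.

Consider first the left hand side. Since $Z$ is compact and $\Lambda$ is discrete, for small $\eta$ only weights $\mu\in\lambda\pm\tau+Z$ contribute. They lie in $\lambda-2\tau+\mathcal C$, so they are dominant. By (\ref{eqn:box}), the left hand side is a convex combination of the corresponding numbers $m(\mu)$. With the sign $+$, admissibility gives $\mu-\lambda\in\Gamma$, and so $m(\mu)\ge m(\lambda)$. With the sign $-$, it gives $\lambda-\mu\in\Gamma$, and so $m(\mu)\le m(\lambda)$.

As $\eta\to0$, the right hand side tends to an average of $v$ over points $z\in\lambda\pm\tau+Z$. With the sign $+$ we have $\lambda+2\tau-z\in\mathcal C$. With the sign $-$ we have $z-(\lambda-2\tau)\in\mathcal C$. By Lemma \ref{lem:v},
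\begin{equation}\label{eqn:sandwich}
v(\lambda-2\tau)\le m(\lambda)\le v(\lambda+2\tau).
\end{equation}
Taking $\lambda=3\tau\in\Gamma$ shows that $v$ is not identically zero, so it is positive.

Finally, $\lambda-t\tau\in\mathcal C$ implies that both
$$\Big(1+\frac2t\Big)\lambda-(\lambda+2\tau)\qquad\text{and}\qquad(\lambda-2\tau)-\Big(1-\frac2t\Big)\lambda$$
belong to $\mathcal C$. The theorem follows from (\ref{eqn:sandwich}), by the monotonicity and the homogeneity of $v$.
\end{proof}

\section{Proof of Theorem \ref{thm:kron}}

By Schur--Weyl duality, if $\gamma=(\gamma^1,\dots,\gamma^\ell)$ has size $k$, then $g(\gamma)$ is the dimension of the space of $S_k$-invariants in the tensor product of the irreducible representations $[\gamma^a]$. We shall use the theorem of Bessenrodt and Behns \cite{bb} that $g(\beta,\beta,\beta)>0$ for every self-conjugate partition $\beta$.

\begin{lem}\label{lem:conductor}
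For every integer $L\ge1$ there is an explicit $\tau_L\in\Gamma$, of size at most $4\ell n^2L$, with the following property. If all entries of $\eta\in\Lambda\otimes\mathbb R$ lie in $[-L,L]$, then $\tau_L+\eta\in\mathcal C$. If moreover $\eta\in\Lambda$, then $\tau_L+\eta\in\Gamma$.
\end{lem}

\begin{proof}
We number the $\ell$ slots of a tuple modulo $\ell$. For a slot $a$ and $1\le j\le n$, define two tuples of partitions with at most $n$ rows.
\begin{itemize}
\item $e_j^a$ has the column $(1^j)$ in the slots $a+1$ and $a+2$, and the row $(j)$ in all other slots.
\item $h_j^a$ has the hook $(j,1^{j-1})$ in the slots $a$, $a+1$ and $a+2$, and the row $(2j-1)$ in all other slots.
\end{itemize}
The first lies in $\Gamma$ because the square of the sign representation is trivial. The second lies in $\Gamma$ because the hook is self-conjugate. For $j=1$, both equal the tuple $e$ with one box in each slot.

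The difference $h_j^a-e_j^a$ is $(0,1^{j-1})$ in the slot $a$, and $(j-1)$ in all other slots. Let $\varepsilon_j^a$ be the standard basis of $(\mathbb R^n)^\ell$. Then for $j\ge2$,
$$
\varepsilon_j^a-\varepsilon_1^a=(h_j^a-e_j^a)-(h_{j-1}^a-e_{j-1}^a)-e .
$$
If $\eta=(\eta_j^a)$ has size $s$, then $\eta=s\,e+\sum_a\sum_{j\ge2}\eta_j^a(\varepsilon_j^a-\varepsilon_1^a)$. Summing by parts, with $\eta_{n+1}^a:=0$, we find
$$
\eta=\Big(s-\sum_a\sum_{j=2}^n\eta_j^a\Big)e+\sum_a\sum_{j=2}^n(\eta_j^a-\eta_{j+1}^a)(h_j^a-e_j^a).
$$
The first coefficient has absolute value at most $2\ell nL$, and the others at most $2L$. So we set
$$
\tau_L:=2\ell nL\,e+2L\sum_a\sum_{j=2}^n(h_j^a+e_j^a).
$$
Then $\tau_L+\eta$ is a nonnegative combination of elements of $\Gamma$, with integer coefficients when $\eta\in\Lambda$. The size of $\tau_L$ is $\ell L(3n^2+3n-4)\le4\ell n^2L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kron}]
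(1) Give $G=U(n)^\ell$ the standard Euclidean product. Then $d_G=\ell n^2$, and $N=\sqrt{\ell+n}$ is a bound for $W$. Put $L:=\lceil52\,\ell^2n^4\sqrt{\ell+n}\rceil$ and $\tau:=\tau_L$. The size of $\tau$ is at most $210\,\ell^3n^6\sqrt{\ell+n}$.

Let $\gamma\in\mathcal C\cap\Lambda$ have size $k$. The case $k=0$ is trivial. If $k\ge1$, then $\gamma/k\in\Phi_+(M)$. By Corollary \ref{cor:polytope}, there is $\gamma'\in\Gamma$ of size $k$ with $|\gamma-\gamma'|\le L$. By Lemma \ref{lem:conductor},
$$\gamma+\tau=\gamma'+\big(\tau_L+\gamma-\gamma'\big)\in\Gamma.$$

(2) Let $G$ be the image of $U(n)^3$ in $U(W)$. It contains the scalars, and its weight lattice is $\Lambda$. By Lemma \ref{lem:conductor}, $\Gamma$ generates $\Lambda$, so Assumption \ref{asmpt:linear} holds.

Each coordinate is nonzero on $n^2$ weights of $W$ and on $n-1$ positive roots, with values $\pm1$. Hence the elements of $Z$ have entries in $[-n^2,n^2]$. So $\tau:=\tau_{n^2}$ is admissible, and its size is at most $12n^4$. Theorem \ref{thm:mult} with $t=3$ gives $g(\gamma+3\tau)>0$.

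(3) The $\ell^1$-norm of $\tau$ is at most $36n^4$. So $\gamma\in t\tau+\mathcal C$, with $t:=\rho/(36n^4)>2$. Here $0\le c<n^3$, and therefore $2c/t\le72n^7/\rho\le1/2$. By Theorem \ref{thm:mult},
$$
1-\frac{2c}t\le\frac{g(\gamma)}{v(\gamma)}\le e^{2c/t}\le1+\frac{4c}t ,
$$
which gives the stated bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{be} J. Beck, On a geometric problem of Erd\H{o}s, S\'ark\"ozy, and Szemer\'edi concerning vector sums, European J. Combin. 4 (1983), 1--10.

\bibitem{bb} C. Bessenrodt, C. Behns, On the Durfee size of Kronecker products of characters of the symmetric group and its double covers, J. Algebra 280 (2004), 132--144.

\bibitem{bcv} A. Botero, M. Christandl, P. Vrana, Large deviation principle for moment map estimation, Electron. J. Probab. 26 (2021).

\bibitem{bor} E. Briand, R. Orellana, M. Rosas, Reduced Kronecker coefficients and counter-examples to Mulmuley's strong saturation conjecture SH, Comput. Complexity 18 (2009), 577--600.

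\bibitem{br} M. Brion, Sur l'image de l'application moment, Lecture Notes in Math. 1296, Springer, 1987, 177--192.

\bibitem{bci} P. B\"urgisser, M. Christandl, C. Ikenmeyer, Nonvanishing of Kronecker coefficients for rectangular shapes, Adv. Math. 227 (2011), 2082--2091.

\bibitem{bcmw} P. B\"urgisser, M. Christandl, K. Mulmuley, M. Walter, Membership in moment polytopes is in NP and coNP, SIAM J. Comput. 46 (2017), 972--991.

\bibitem{cdw} C. Chindris, H. Derksen, J. Weyman, Counterexamples to Okounkov's log-concavity conjecture, Compos. Math. 143 (2007), 1545--1557.

\bibitem{cdkw} M. Christandl, B. Doran, S. Kousidis, M. Walter, Eigenvalue distributions of reduced density matrices, Comm. Math. Phys. 332 (2014), 1--52.

\bibitem{cm} M. Christandl, G. Mitchison, The spectra of quantum states and the Kronecker coefficients of the symmetric group, Comm. Math. Phys. 261 (2006), 789--797.

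\bibitem{ce} H. Cohn, N. Elkies, New upper bounds on sphere packings I, Ann. of Math. 157 (2003), 689--714.

\bibitem{dm} W. Dahmen, C. Micchelli, The number of solutions to linear Diophantine equations and multivariate splines, Trans. Amer. Math. Soc. 308 (1988), 509--532.

\bibitem{dem} H. Derksen, V. Makam, An exponential lower bound for the degrees of invariants of cubic forms and tensor actions, Adv. Math. 368 (2020).

\bibitem{dv} M. Duflo, M. Vergne, Kirillov's formula and Guillemin--Sternberg conjecture, C. R. Math. Acad. Sci. Paris 349 (2011), 1213--1217.

\bibitem{fw} C. Franks, M. Walter, Minimal length in an orbit closure as a semiclassical limit, arXiv:2004.14872.

\bibitem{ga} A. Galasso, Scaling limits for equivariant Szeg\H{o} kernels near a singular point of the moment map and applications to K\"ahler reduction, arXiv:2611.30311.

\bibitem{gs} V. Guillemin, S. Sternberg, Geometric quantization and multiplicities of group representations, Invent. Math. 67 (1982), 515--538.

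\bibitem{he} G. Heckman, Projections of orbits and asymptotic behavior of multiplicities for compact connected Lie groups, Invent. Math. 67 (1982), 333--356.

\bibitem{imw} C. Ikenmeyer, K. Mulmuley, M. Walter, On vanishing of Kronecker coefficients, Comput. Complexity 26 (2017), 949--992.

\bibitem{ki} A. A. Kirillov, Lectures on the orbit method, Grad. Stud. Math. 64, Amer. Math. Soc., 2004.

\bibitem{kt} A. Knutson, T. Tao, The honeycomb model of $GL_n(\mathbb C)$ tensor products I, J. Amer. Math. Soc. 12 (1999), 1055--1090.

\bibitem{mz} X. Ma, W. Zhang, Bergman kernels and symplectic reduction, Ast\'erisque 318 (2008).

\bibitem{mcs} C. McSwiggen, Box splines, tensor product multiplicities and the volume function, Algebr. Comb. 4 (2021), 435--464.

\bibitem{na} H. Narayanan, Estimating certain non-zero Littlewood--Richardson coefficients, Proceedings of FPSAC 2014.

\bibitem{ne} L. Ness, A stratification of the null cone via the moment map, with an appendix by D. Mumford, Amer. J. Math. 106 (1984), 1281--1329.

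\bibitem{ok} A. Okounkov, Brunn--Minkowski inequality for multiplicities, Invent. Math. 125 (1996), 405--411.

\bibitem{pao} R. Paoletti, Szeg\"o kernel equivariant asymptotics under Hamiltonian Lie group actions, arXiv preprint, April 2021.

\bibitem{st} R. Starr, Quasi-equilibria in markets with non-convex preferences, Econometrica 37 (1969), 25--38.

\bibitem{yu} V. A. Yudin, Packings of balls in Euclidean space, and extremal problems for trigonometric polynomials, Discrete Math. Appl. 1 (1991), 69--72.

\end{thebibliography}
\end{document}
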